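# Higher bounded cohomology of surface homeomorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a closed orientable surface of genus $g\ge1$. We prove that the bounded cohomology of $\mathrm{Homeo}_0(S)$ and of $\mathrm{Diff}_0(S)$ is infinite-dimensional in every degree from $2$ to $\max\{3,6g-6\}$. The main tool extends the Bestvina–Fujiwara theorem to all degrees: a group acting on a hyperbolic space with two independent, inequivalent loxodromics contains a free subgroup of rank two all of whose bounded classes extend. It follows that many big mapping class groups have infinite-dimensional third bounded cohomology.

## 1. Introduction

All groups are discrete and all coefficients are real and trivial. We write $EH_b^n(G)$ for the kernel of $H^n_b(G)\to H^n(G)$, and $\overline{EH}{}^n_b(G)$ for its quotient by the classes of zero seminorm. Throughout, $F=\langle a,b\rangle$ is the free group of rank two.

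### Previous results

Let $S$ be a closed orientable surface. The problem is to decide whether $\mathrm{Homeo}_0(S)$ and $\mathrm{Diff}_0(S)$ have bounded cohomology beyond degree two.

* For the sphere, Monod and Nariman [MN] proved that $H^2_b$ and $H^3_b$ vanish.
* In positive genus, Bowden, Hensel and Webb [BHW] proved that $H^2_b$ is infinite-dimensional, using the fine curve graph. See [Bö, JL] for recent developments in degree two.
* For the *area-preserving* subgroups, higher classes were constructed by Brandenbursky and Marcinkowski [BrM], Kimura [Ki] and Nitsche [Ni], and in all degrees by Brandenbursky [Bra]. These constructions integrate against an invariant measure, which the full groups do not have.
* Frigerio, Pozzetti and Sisto [FPS] extended quasi-cocycles of all degrees from hyperbolically embedded subgroups. Hence acylindrically hyperbolic groups have infinite-dimensional $H^3_b$; see also [FFPS]. The groups $\mathrm{Homeo}_0(S)$ and $\mathrm{Diff}_0(S)$ are simple, so this does not apply to them.
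* Beyond acylindrical hyperbolicity, the criteria of Bestvina–Fujiwara [BF] and Handel–Mosher [HM] concern degree two. So do their applications to big mapping class groups [Ra, HQR].

To our knowledge, for $S$ closed of positive genus, no nonzero bounded class of degree at least three was known on $\mathrm{Homeo}_0(S)$ or $\mathrm{Diff}_0(S)$.

### New results

Let $S$ be a connected surface without boundary, possibly non-compact or non-orientable, with a smooth area density. Let $\mathrm{Homeo}_0(S)$ be the group of homeomorphisms isotopic to the identity. Let $\mathcal D(S)$ be the subgroup generated by the area-preserving diffeomorphisms supported in the interiors of smoothly embedded closed discs.

**Theorem A.** *Suppose that $S$ contains $m\ge1$ disjoint $\pi_1$-injective pairs of pants, or that $S$ is the torus and $m=1$. Let $\mathcal D(S)\le\Gamma\le\mathrm{Homeo}_0(S)$. Then:*

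1. *$\dim\overline{EH}{}^n_b(\Gamma)\ge2^{\aleph_0}$ for $2\le n\le 3m$.*
2. *The classes of zero seminorm in $H^n_b(\Gamma)$ form a space of dimension at least $2^{\aleph_0}$ for $n=3$ and for $5\le n\le3m$.*
3. *$H^n_b(F)$ embeds in $EH^n_b(\Gamma)$ for every $n\ge2$.*

For a closed orientable surface of genus $g\geq1$, this gives
$$\dim H^n_b(\mathrm{Homeo}_0(S))=\infty,\quad \dim H^n_b(\mathrm{Diff}_0(S))=\infty\qquad\text{for }2\le n\le\max\{3,6g-6\}.$$
Thus the sphere is the only closed orientable surface for which $H^3_b$ of these groups vanishes. For surfaces of infinite type, (1) holds in every degree $n\geq2$. We do not decide what happens for closed surfaces above the stated range.

Theorem A rests on a general extension theorem. The Bestvina–Fujiwara equivalence relation $\sim$ is recalled in §2.

**Theorem B.** *Let $G$ act by isometries on a geodesic hyperbolic space $X$, and let $g_1\not\sim g_2$ be independent loxodromic elements. There are an embedding $\iota\colon F\to\langle g_1,g_2\rangle\le G$ and bounded linear maps*
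$$\Theta\colon H^n_b(F)\to EH^n_b(G)\qquad(n\ge2)$$
*with $\iota^*\Theta=\mathrm{id}$. Every class in the image of $\Theta$ is the pullback, under an orbit map, of a bounded $G$-invariant cocycle on $X^{n+1}$.*

The hypothesis is that of [BF, Theorem 1], whose conclusion is $\dim EH^2_b(G)=\infty$.

**Corollary C.** *If $G$ acts on a geodesic hyperbolic space with two independent loxodromics and a WWPD element, then the conclusions of Theorem A hold for $G$ with $m=1$. In particular $\dim H^3_b(G)=\infty$.*

By Rasmussen's theorem [Ra], this applies to every subgroup of a big mapping class group $\mathrm{MCG}(S;p)$ that contains two independent loxodromics of the loop graph and a pseudo-Anosov on a finite-type witness. An example is the mapping class group of the plane minus a Cantor set. By [HQR], it also applies to $\mathrm{MCG}(S)$ whenever $S$ is orientable of infinite type and contains a nondisplaceable subsurface of finite type.

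### Method

As [Ra] shows, a group too large to act acylindrically can still have well-separated axes, because convergence of endpoint pairs in $\partial X\times\partial X$ is controlled by a finite-type witness surface. In §6 we take a similar viewpoint on the fine curve graph, where the witnesses are complements of finite sets.

In this setting, translates of an axis can overlap for a long time and then diverge, so we cannot sum over cosets as in [FPS]. Instead we read a random element of $F$ along each geodesic of $X$. Its dependence on a distant endpoint decays exponentially (§4). The remaining errors are harmless because every bounded class of $F$ has a *Lipschitz* primitive (§3). A coarse version of the aligned chains of Bucher and Monod [BuM] then assembles the data from different geodesics (§5).

## 2. Hyperbolic preliminaries

Let $X$ be a geodesic hyperbolic space with base point $o$ and Gromov product $(x|y)_p$. Geodesics have unit speed and start at time $0$. Fix $\kappa>0$ such that:

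* $(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\kappa$ for all $x,y,z,p$;
* geodesics from $x$ to $y$ and from $x$ to $y'$ are $\kappa$-close at each time $t\le(y|y')_x$.

The *position* of $p$ along $(x,y)$ is $(p|y)_x$. It is $1$-Lipschitz in $p$. If $\gamma$ is a geodesic from $x$ to $y$, then $\gamma(t)$ has position $t$, and
$$d\big(p,\gamma((p|y)_x)\big)\le(x|y)_p+\kappa.\tag{1}$$

A loxodromic isometry $f$ has repelling and attracting points $f^-,f^+\in\partial X$. Two loxodromics are *independent* if they have no common fixed point. We use the Morse lemma and the following standard facts [GH, BH].

**Trees.** Any $n+1$ points of $X$ can be mapped to a metric tree so that their Gromov products change by at most a constant $C_n$.

**Chains.** Suppose $(z_{j-1}|z_{j+1})_{z_j}\le A$ and $d(z_{j-1},z_j)>2A+3\kappa$ for all $j$. Then $(z_i|z_k)_{z_j}\le A+2\kappa$ for $i\le j\le k$.

**Visual distances.** For small $\varepsilon>0$, let $\rho_p(x,y)$ be the infimum of $\sum_{i=1}^k e^{-\varepsilon(x_{i-1}|x_i)_p}$ over all chains $x=x_0,\dots,x_k=y$ with $k\ge1$. It is symmetric, satisfies the triangle inequality, and
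$$\tfrac12e^{-\varepsilon(x|y)_p}\le\rho_p(x,y)\le e^{-\varepsilon(x|y)_p}.$$

**Ping-pong.** Let $f,g$ be loxodromic and $h$ an isometry, with $hf^+\ne g^-$ and $g^+\ne f^-$. For large $N$ the isometry $g^Nhf^N$ is loxodromic, and its pair of fixed points tends to $(f^-,g^+)$.

Now let $G$ act on $X$. For loxodromic $f,g\in G$, write $f\sim g$ if there is a constant $B$ such that, for arbitrarily large $i$, there are $j\ge1$ and $h\in G$ with
$$d(ho,o)\le B,\qquad d(hf^io,g^jo)\le B.$$
This is the equivalence relation of [BF]. Conjugate elements are equivalent, as are elements with the same attracting point. Also, $f\sim g$ if and only if $f^{-1}\sim g^{-1}$.

**Proposition 2.1** ([BF, Proposition 2 and its proof]). *If $g_1\not\sim g_2$ are independent loxodromics, then $\langle g_1,g_2\rangle$ contains loxodromics $f_1,f_2,\dots$ such that all the elements $f_i^{\pm1}$ are pairwise inequivalent in $G$.*

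The $f_i$ are constructed there as words in high powers of $g_1,g_2$ that generate a Schottky group. The result is stated for graphs, but $X$ is equivariantly quasi-isometric to a graph.

**Lemma 2.2.** *If $f\sim g$, then $(g^-,g^+)$ lies in the closure of $G\cdot(f^-,f^+)$ in $\partial X\times\partial X$.*

*Proof.* Take $i,j,h$ as in the definition. Then $j\to\infty$ as $i\to\infty$. The uniform quasi-geodesics $g^{-\lfloor j/2\rfloor}h\langle f\rangle o$ pass within $B$ of $g^{-\lfloor j/2\rfloor}o$ and then of $g^{\lceil j/2\rceil}o$. So their endpoints converge to $g^-$ and $g^+$. ∎

A loxodromic $f$ is *WWPD* if $(f^-,f^+)$ is isolated in its $G$-orbit. The next lemma is known [HM]; we include the short proof.

**Lemma 2.3.** *If $G$ has two independent loxodromics and a WWPD element $f$, then there is a loxodromic $g\not\sim f$ independent of $f$.*

*Proof.* Some loxodromic is independent of $f$. A high power $h$ of it moves $\{f^-,f^+\}$ off itself. For large $N$, the loxodromic $g=f^Nhf^N$ fixes neither $f^-$ nor $f^+$. Yet $(g^-,g^+)$ lies in an open set that meets the orbit of $(f^-,f^+)$ only in $(f^-,f^+)$. Apply Lemma 2.2. ∎

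## 3. Cochains on the free group

In §§3–5, a *$k$-cochain* on $F$ is a left-invariant alternating function $F^{k+1}\to\mathbb R$. The bounded ones compute $H^*_b(F)$ isometrically [Fr]. We write $\delta$ for the coboundary and $\partial_m$ for deletion of the $m$-th entry of a tuple. Identify $F$ with the vertex set of its Cayley tree, with metric $d_F$.

Let $\mathrm{Lip}(c)$ be the supremum of the change in $c$ when one entry moves along one edge. If it is finite, we call $c$ *Lipschitz*. Since $c$ is alternating,
$$|c(u_0,\dots,u_k)|\le\mathrm{Lip}(c)\min_{i\ne j}d_F(u_i,u_j).\tag{2}$$

**Lemma 3.1.** *For each $n\ge2$ there are a constant $K_n$ and a linear map $\mathsf P$ from bounded $n$-cocycles to $(n-1)$-cochains such that*
$$\delta\mathsf P\omega=\omega,\qquad\mathrm{Lip}(\mathsf P\omega)\le K_n\|\omega\|_\infty.$$
*If $e$ is a bounded $(n-1)$-cochain, then $\mathsf P\delta e=e$ when $n=2$, and $\mathsf P\delta e=e-\delta e'$ with $e'$ Lipschitz when $n\ge3$.*

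*Proof.* Give the space $\Lambda^{k+1}\mathbb R[F]$ of alternating $k$-chains its $\ell^1$-norm. If $\mu\in\mathbb R[F]$ is a probability measure and $z$ is a cycle of positive degree, then $\partial(\mu\wedge z)=z$.

For a tuple $\sigma=(u_0,\dots,u_k)$, let $N(\sigma)$ be the number of vertices in its convex hull, and let $\mu_\sigma$ be the uniform probability measure on them. Let $\mathrm{path}(u,v)$ be the sum of the oriented edges from $u$ to $v$. Define inductively
$$\mathsf H\sigma=\mu_\sigma\wedge z_\sigma,\qquad z_\sigma=\begin{cases}\sigma-\mathrm{path}(\sigma),&k=1,\\ \sigma-\mathsf H\partial\sigma,&k\ge2.\end{cases}$$
This is alternating and equivariant. In a tree, $\mathrm{path}\circ\partial=0$ on $2$-chains. By induction every $z_\sigma$ is therefore a cycle, and $\partial\mathsf H\sigma=z_\sigma$. Induction also gives $\|z_\sigma\|_1=O_k(N(\sigma))$.

Let $\sigma'$ be obtained from $\sigma$ by moving one entry along an edge. The two hulls differ in at most two vertices, so $\|\mu_\sigma-\mu_{\sigma'}\|_1\le4/N(\sigma)$. Hence
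$$\|\mathsf H\sigma-\mathsf H\sigma'\|_1\le\frac{4\|z_\sigma\|_1}{N(\sigma)}+\|z_\sigma-z_{\sigma'}\|_1=O_k(1).$$
Here the last term is at most $3$ if $k=1$, and is bounded by induction if $k\geq 2$.

For a bounded $n$-cocycle $\omega$, the cochain $\omega\circ\mathsf H$ is thus Lipschitz with the required bound. It is a primitive of $\omega$, because $\partial\mathsf H+\mathsf H\partial=\mathrm{id}$ in degrees at least two.

For $n\ge3$, put $\mathsf P\omega=\omega\circ\mathsf H$. Then $\mathsf P\delta e=e-\delta(e\circ\mathsf H)$, as required.

For $n=2$, the function $q(u)=\omega(\mathsf H(1,u))$ is a quasimorphism. Let $\chi\colon F\to\mathbb R$ be the homomorphism with $\chi(u)=\lim_j q(u^j)/j$ for $u=a,b$. These two values are bounded by $\mathrm{Lip}(\omega\circ\mathsf H)$. Put
$$\mathsf P\omega(u,v)=\omega(\mathsf H(u,v))-\chi(u^{-1}v).$$
If $\omega=\delta e$, then $\omega\circ\mathsf H=e-e\circ\mathrm{path}$. The map $u\mapsto e(\mathrm{path}(1,u))$ is a homomorphism, necessarily equal to $-\chi$. So $\mathsf P\delta e=e$. ∎

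The next lemma is the combinatorial content of the Bucher–Monod chain map [BuM]. In a tree, let $\pi_{x,y}$ be the projection onto $[x,y]$.

**Lemma 3.2.** *Let $x_0,\dots,x_n$ be points of a metric tree, with $n\ge2$, and fix $j$. Call $m\ne j$ regular if the points $\pi_{x_j,x_m}(x_i)$, $i\ne m$, are distinct. The regular indices split into pairs $\{m,m'\}$ with the following property. There is a tuple $q=(q_0,\dots,q_n)$ in $[x_j,x_m]\cap[x_j,x_{m'}]$ such that*
$$q_m=q_{m'},\qquad q_i=\pi_{x_j,x_m}(x_i)\ \ (i\ne m),\qquad q_i=\pi_{x_j,x_{m'}}(x_i)\ \ (i\ne m').$$

*Proof.* Let $m$ be regular. Let $m'\ne m$ be the index whose projection $z$ to $[x_j,x_m]$ is farthest from $x_j$. Then $m'\ne j$ and $[x_j,x_m]\cap[x_j,x_{m'}]=[x_j,z]$. Each $x_i$ with $i\ne m,m'$ projects strictly before $z$, so it has the same projection to both segments. The point $x_m$ projects to $z$ on $[x_j,x_{m'}]$. Thus $m'$ is regular with partner $m$, and we take $q_m=q_{m'}=z$. ∎

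If $c$ is alternating and $q$ is any tuple with $q_m=q_{m'}$, $m\neq m'$, then
$$(-1)^mc(\partial_mq)+(-1)^{m'}c(\partial_{m'}q)=0.\tag{3}$$

Define $\beta$ on alternating chains of $F$ to be the identity in degree $0$, and otherwise
$$\beta(u)=\sum_{i<j}\pi_{u_i,u_j}(u),\qquad u=(u_0,\dots,u_n),$$
where the projection is applied to every entry. It is the identity in degree $1$. For $n\ge2$,
$$\partial\beta u-\beta\partial u=\sum_j\sum_{m\ne j}(-1)^m\pi_{u_j,u_m}(\partial_mu),$$
which vanishes by Lemma 3.2 and (3). So $\beta$ is an equivariant chain map, bounded in each degree, that extends the identity. By the usual cone construction it is equivariantly and boundedly homotopic to the identity. Therefore
$$[\omega\circ\beta]=[\omega]\quad\text{in }H^n_b(F).\tag{4}$$

## 4. Reading words along geodesics

Assume the hypotheses of Theorem B. Take $f_1,\dots,f_4$ from Proposition 2.1, and call the eight elements of $\mathcal S=\{f_1^{\pm1},\dots,f_4^{\pm1}\}$ *colours*. From now on $C$ denotes a constant depending only on these data, and in §5 also on the degree.

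### 4.1 Constants

The colours have distinct attracting points. So there is $A$ such that
$$(s^io\,|\,s'^jo)_o\le A\qquad(s\ne s'\in\mathcal S,\ i,j\ge0).$$
Enlarge $A$ so that every geodesic from $s^io$ to $s^jo$ lies in the $A$-neighbourhood of $\{s^io,\dots,s^jo\}$. Put $A_1=A+3\kappa$.

Given $B$, say that an oriented geodesic segment *has colour $s$* if, for any points $x\le y$ on it, there are $h\in G$ and $j\ge0$ with $d(x,ho)\le B$ and $d(y,hs^jo)\le B$. Subsegments inherit this property. By the Morse lemma we can fix $B$ so that:

**(C1)** A geodesic whose initial and terminal points lie within $A_1$ of $hs^io$ and $hs^jo$, with $i\le j$, has colour $s$.

Since the colours are pairwise inequivalent, there is $L$ such that:

**(C2)** A segment of length at least $L$ has at most one colour.

Put $\lambda=2A_1+3\kappa+1$. Choose $\ell$, and then an integer $r>0$, with
$$\ell>\max\{L,\ 2\lambda,\ A_1+\varepsilon^{-1}\log4\},\qquad d(o,s^ro)>2\ell+3A_1\quad(s\in\mathcal S).$$

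### 4.2 Sites and weights

A *site* is a pair $\xi=(h,s)\in G\times\mathcal S$. It has colour $s$, *centre* $p=ho$ and *ends* $\xi^\pm=hs^{\pm r}o$. Its position along $(x,y)$ is that of its centre.

Let $\psi(t)=\min\{1,\max\{0,2-t\}\}$. The *weight* of $\xi$ for $(x,y)$ is
$$W_\xi(x,y)=\psi\Big(e^{2\varepsilon\ell}\max\{\rho_p(x,\xi^-),\rho_p(y,\xi^+)\}\Big).$$
The following properties are immediate.

**(W1)** Weights are $G$-invariant, and $W_{(h,s)}(x,y)=W_{(h,s^{-1})}(y,x)$.

**(W2)** If $(x|\xi^-)_p\ge2\ell$ and $(y|\xi^+)_p\ge2\ell$, then $W_\xi(x,y)=1$.

**(W3)** $|W_\xi(x,y)-W_\xi(x,y')|\le Ce^{-\varepsilon(y|y')_p}$.

**Lemma 4.1.** *Let $\gamma$ be a geodesic from $x$ to $y$. Let $\xi=(h,s)$ have positive weight for $(x,y)$ and position $t$. Then its centre is within $A_1$ of $\gamma(t)$, and $\gamma|_{[t-\ell,t+\ell]}$ is defined and has colour $s$. Consequently, sites of positive weight and different colours have positions more than $\ell$ apart.*

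*Proof.* Both $(x|\xi^-)_p$ and $(y|\xi^+)_p$ exceed $2\ell-\varepsilon^{-1}\log4>\ell+A_1$. Since $(\xi^-|\xi^+)_p\le A$, hyperbolicity gives $(x|y)_p\le A+2\kappa$. The first claim follows from (1).

Consider the points of $[p,\xi^-]$ and $[p,\xi^+]$ at distance $\ell+(x|y)_p$ from $p$. They are $\kappa$-close to the corresponding points of $[p,x]$ and $[p,y]$. Those in turn are $\kappa$-close to $\gamma(t-\ell)$ and $\gamma(t+\ell)$. The original two points are also $A$-close to points $hs^io$ and $hs^jo$ with $i\le0\le j$. So (C1) applies. The last claim follows from (C2). ∎

### 4.3 The words

Define $\theta\colon\mathcal S\times\mathcal S\to F$ by
$$\theta(f_1,f_2)=a,\quad\theta(f_2^{-1},f_1^{-1})=a^{-1},\quad\theta(f_3,f_4)=b,\quad\theta(f_4^{-1},f_3^{-1})=b^{-1},$$
and $\theta=1$ on all other pairs. Note that $\theta(s'^{-1},s^{-1})=\theta(s,s')^{-1}$.

For $x,y\in X$ and a threshold $\tau\in(0,1)$, let $Z(x,y,\tau)$ be the set of positions of the sites with $W_\xi(x,y)>\tau$. By Lemma 4.1 this is a coloured subset of $[0,d(x,y)]$ in which points of different colours are more than $\ell$ apart. Read from left to right, such a set splits into finitely many maximal runs of one colour. We call them *blocks*.

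For $0\le t\le d(x,y)$, let $s_1,\dots,s_q$ be the colours of the successive blocks of $Z(x,y,\tau)\cap[0,t]$. Put
$$\varphi^\tau_{x,y}(t)=\theta(s_1,s_2)\,\theta(s_2,s_3)\cdots\theta(s_{q-1},s_q)\in F,$$
with value $1$ if $q\le1$.

This element is determined by which colours occur in each set $[j,j+1)\cap[0,t]$, $j\in\mathbb Z$. So it is a step function of $\tau$. It does not change when $(x,y)$ is translated by $G$. Moreover,
$$d_F\big(\varphi^\tau_{x,y}(t),\varphi^\tau_{x,y}(t')\big)\le|t-t'|+1,\tag{5}$$
and, with $w=\varphi^\tau_{x,y}(d(x,y))$,
$$d_F\big(\varphi^\tau_{x,y}(t),\ w\,\varphi^\tau_{y,x}(d(x,y)-t)\big)\le1.\tag{6}$$
Inequality (5) holds because successive blocks are more than $1$ apart. For (6), note that $Z(y,x,\tau)$ is the mirror image of $Z(x,y,\tau)$ with inverted colours. The readings up to $t$ from the two ends stop in the same block or in adjacent blocks.

The following is the key estimate.

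**Lemma 4.2.** *For all $x,y,y'\in X$ and $0\le t\le(y|y')_x$,*
$$\int_0^1d_F\big(\varphi^\tau_{x,y}(t),\varphi^\tau_{x,y'}(t)\big)\,d\tau\le C.$$

*Proof.* Put $D=(y|y')_x$. Let $\gamma,\gamma'$ be geodesics from $x$ to $y,y'$. They are $\kappa$-close on $[0,D]$. Write $t_\xi,t'_\xi$ for the positions of a site $\xi$ along $(x,y)$ and $(x,y')$.

Let $\Xi$ be the set of sites with centre within $A_1+\kappa$ of $\gamma([0,D])$. By Lemma 4.1, it contains every site that, for one of the two pairs, has positive weight and position at most $D$.

Let $\xi\in\Xi$ have centre $p$. Since positions are $1$-Lipschitz,
$$|t_\xi-t'_\xi|\le2A_1+3\kappa=\lambda-1.$$
Also $d(p,y)\ge d(x,y)-t_\xi$ and $d(p,y')\ge d(x,y')-t'_\xi$. Hence
$$(y|y')_p\ge D-t_\xi-\lambda.\tag{7}$$

For an integer $j\in[0,D]$ and a colour $s$, let $\Xi_{j,s}$ consist of the sites in $\Xi$ of colour $s$ with $t_\xi\in[j,j+1)$. Let $M_{j,s}$ and $M'_{j,s}$ be the suprema of $W_\xi(x,y)$ and $W_\xi(x,y')$ over $\Xi_{j,s}$, taken to be $0$ if this set is empty. By (W3) and (7),
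$$|M_{j,s}-M'_{j,s}|\le Ce^{-\varepsilon(D-j)}.$$
Call $(j,s)$ *bad for $\tau$* if exactly one of $M_{j,s},M'_{j,s}$ exceeds $\tau$. Let $\Delta(\tau)$ be the largest value of $D-j$ over bad pairs, or $0$ if there are none. Then
$$\int_0^1\Delta(\tau)\,d\tau\le\sum_{j,s}(D-j)\,|M_{j,s}-M'_{j,s}|\le C.\tag{8}$$

Fix $\tau$, and write $Z,Z'$ for the two coloured sets and $\varphi,\varphi'$ for the two word maps. Suppose first that $t\le D-\Delta(\tau)-\lambda-1$.

A point of $Z\cap[0,t]$ or of $Z'\cap[0,t]$ comes from a site in some $\Xi_{j,s}$ with $j\le t+\lambda$. This pair $(j,s)$ is not bad. So every point of $Z\cap[0,t]$ is within $\lambda$ of a point of $Z'$ of the same colour, and vice versa.

It follows that in $U=(Z\cup Z')\cap[0,t]$, points of different colours are more than $\ell-\lambda>\lambda$ apart. Let $s_1,\dots,s_q$ be the colours of the blocks of $U$. Take a point in a block other than the last. Its partner in the other set is within $\lambda$ of it, so lies in $[0,t]$ and in the same block. Thus every block of $U$, except possibly the last, meets both $Z$ and $Z'$.

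The colour sequences of $Z\cap[0,t]$ and $Z'\cap[0,t]$ are therefore each equal to $s_1,\dots,s_{q-1}$ or to $s_1,\dots,s_q$. Hence $d_F(\varphi(t),\varphi'(t))\le1$.

For general $t\le D$, compare with the time $\max\{0,t-\Delta(\tau)-\lambda-1\}$, using (5) and $\varphi(0)=\varphi'(0)=1$. This gives $d_F(\varphi(t),\varphi'(t))\le2\Delta(\tau)+C$. Now apply (8). ∎

### 4.4 The free subgroup

Define $\iota\colon F\to G$ by
$$\iota(a)=f_1^{2r}f_2^{2r},\qquad\iota(b)=f_3^{2r}f_4^{2r},$$
and write $o_u=\iota(u)o$.

**Lemma 4.3.** *The homomorphism $\iota$ is injective. For all $u,v,w\in F$ and all $\tau$,*
$$d_F\Big(u\,\varphi^\tau_{o_u,o_v}\big((o_w|o_v)_{o_u}\big),\ \pi_{u,v}(w)\Big)\le C.$$

*Proof.* By invariance assume $u=1$. Let $v$ have length $k$. Substituting in its reduced word gives $\iota(v)=e_1^re_2^r\cdots e_{4k}^r$, where the $e_j$ are colours, $e_{j+1}\ne e_j^{-1}$ for all $j$, and $e_{j+1}=e_j$ for odd $j$. Put $z_j=e_1^r\cdots e_j^ro$. The chain property gives
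$$(z_i|z_{i'})_{z_j}\le A+2\kappa\qquad(i\le j\le i').\tag{9}$$

Let $\gamma$ be a geodesic from $o$ to $o_v$, and let $t_j$ be the position of $z_j$. By (9), (1) and the choice of $r$, we have $t_j-t_{j-1}>2\ell$ and $d(z_j,\gamma(t_j))\le A_1$. By (C1), the segment $\gamma|_{[t_{j-1},t_j]}$ has colour $e_j$. By Lemma 4.1 and (C2), every site of positive weight with position in $[t_{j-1},t_j]$ has colour $e_j$.

For odd $j$, the site $(e_1^r\cdots e_j^r,e_j)$ has centre $z_j$ and ends $z_{j-1},z_{j+1}$. It has weight $1$ by (W2), since
$$(z_0|z_{j-1})_{z_j}=d(z_{j-1},z_j)-(z_0|z_j)_{z_{j-1}}\ge2\ell,$$
and likewise at the other end.

So for every $\tau$, the colour sequence up to time $t_{4i}$ is $e_1,e_3,\dots,e_{4i-1}$. The transition inside a letter of $v$ contributes that letter. A transition between two letters contributes $1$, because its first colour is one of $f_2,f_4,f_1^{-1},f_3^{-1}$. Thus $\varphi^\tau_{o,o_v}(t_{4i})$ is the prefix of $v$ of length $i$. In particular $o_v$ determines $v$, so $\iota$ is injective.

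Finally let $w'=\pi_{1,v}(w)$, a prefix of $v$. We have
$$(o_w|o_v)_o-(o_{w'}|o_v)_o=(o_w|o_v)_{o_{w'}}-(o|o_w)_{o_{w'}}.$$
The vertex $w'$ lies on $[w,v]$ and on $[1,w]$. By (9), applied to these two segments, both terms on the right lie in $[0,A+2\kappa]$. Now use (5). ∎

## 5. Proof of Theorem B

Let $c$ be a Lipschitz $k$-cochain on $F$, with $k\ge1$. For $x,y\in X$ define
$$c_{x,y}(p_0,\dots,p_k)=\int_0^1c\Big(\varphi^\tau_{x,y}\big((p_0|y)_x\big),\dots,\varphi^\tau_{x,y}\big((p_k|y)_x\big)\Big)\,d\tau.$$
Then put
$$\widehat c\,(x_0,\dots,x_k)=\sum_{i<j}c_{x_i,x_j}(x_0,\dots,x_k).$$
The function $\widehat c$ on $X^{k+1}$ is $G$-invariant and depends linearly on $c$. If $c$ is bounded, then $\|\widehat c\,\|_\infty\le\binom{k+1}2\|c\|_\infty$.

**Lemma 5.1.** $\ \|\delta\widehat c-\widehat{\delta c}\,\|_\infty\le C\,\mathrm{Lip}(c)$.

*Proof.* Write $\approx$ for equality up to an error of at most $C\,\mathrm{Lip}(c)$. Let $n=k+1$ and $\mathbf x=(x_0,\dots,x_n)$.

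We have $(\delta c)_{x,y}=\delta(c_{x,y})$. By (6) and the invariance of $c$, we also have $c_{x,y}\approx c_{y,x}$. Expanding the definitions gives
$$\widehat{\delta c}\,(\mathbf x)-\delta\widehat c\,(\mathbf x)\approx\sum_j\sum_{m\ne j}(-1)^mc_{x_j,x_m}(\partial_m\mathbf x).$$
Approximate $\mathbf x$ by points $\bar x_i$ of a tree. Fix $j$ and apply Lemma 3.2 to the $\bar x_i$.

If $m$ is not regular, two of the positions $(x_i|x_m)_{x_j}$, $i\ne m$, differ by at most $2C_n$. By (5) and (2), the $m$-th term is $\approx0$.

Let $\{m,m'\}$ be a pair of regular indices, with tuple $q$. Put
$$t_i=\min\{d(\bar x_j,q_i),\ (x_m|x_{m'})_{x_j}\}.$$
Then $t_m=t_{m'}$. The number $t_i$ is within $2C_n$ of $(x_i|x_m)_{x_j}$ for $i\ne m$, and within $2C_n$ of $(x_i|x_{m'})_{x_j}$ for $i\ne m'$. By (5) we may replace the positions in both terms by the $t_i$. By Lemma 4.2 we may then replace $\varphi^\tau_{x_j,x_{m'}}$ by $\varphi^\tau_{x_j,x_m}$. With $u^\tau=(\varphi^\tau_{x_j,x_m}(t_i))_{i=0}^n$, the sum of the two terms is therefore
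$$\approx\int_0^1\Big[(-1)^mc(\partial_mu^\tau)+(-1)^{m'}c(\partial_{m'}u^\tau)\Big]d\tau.$$
This vanishes by (3). ∎

Let $\omega$ be a bounded $n$-cocycle on $F$, with $n\ge2$, and let $c=\mathsf P\omega$. By Lemmas 3.1 and 5.1, $\delta\widehat c$ is a $G$-invariant cocycle on $X^{n+1}$ of norm at most $C\|\omega\|_\infty$. Let $\Theta[\omega]$ be the class of its pullback under $g\mapsto go$. This class is exact by construction.

*The map $\Theta$ is well defined.* Suppose $\omega=\delta e$ with $e$ bounded. If $n=2$, then $\widehat c=\widehat e$ is bounded. If $n\ge3$, then $c=e-\delta e'$ with $e'$ Lipschitz, so
$$\delta\widehat c=\delta\big(\widehat e+\delta\widehat{e'}-\widehat{\delta e'}\big).$$
The invariant cochain in parentheses is bounded, by Lemma 5.1. Thus $\Theta$ is a well-defined bounded linear map.

*It is a section of $\iota^*$.* By Lemma 4.3, the $F$-invariant function
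$$(u_0,\dots,u_{n-1})\mapsto\widehat c\,(o_{u_0},\dots,o_{u_{n-1}})$$
differs from $c\circ\beta$ by a bounded function. Taking coboundaries and using (4), we get $\iota^*\Theta[\omega]=[\omega\circ\beta]=[\omega]$. This proves Theorem B. ∎

## 6. Inequivalent axes from finite-type witnesses

Let $\Sigma$ be a closed orientable surface of positive genus. The vertices of the *fine curve graph* $\mathcal C^\dagger(\Sigma)$ are the essential simple closed curves, not taken up to isotopy. Two curves are adjacent if they are disjoint or, on the torus, if they meet at most once. The graph is connected and hyperbolic [BHW, Theorem 3.8 and Remark 3.2], and $\mathrm{Homeo}(\Sigma)$ acts on it. Write $d^\dagger$ for its metric.

Let $P\subset\Sigma$ be finite with $|P|\ge2$, and let $V=\Sigma\setminus P$. A vertex $x$ that misses $P$ defines a vertex $\bar x$ of the ordinary curve graph $\mathcal C(V)$. As in [BHW],
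$$d_V(\bar x,\bar y)\le2\,d^\dagger(x,y).\tag{10}$$
Indeed, a homeomorphism supported near $P$ and away from $x\cup y$ moves all the curves of a geodesic from $x$ to $y$ off $P$. Curves meeting at most once have distance at most $2$ in $\mathcal C(V)$.

For a curve $\alpha$ of $V$, let $d_\alpha$ be the annular projection distance [MM2]. It is defined on curves at distance at least $2$ from $\alpha$, satisfies the triangle inequality, and is invariant under mapping classes fixing $\alpha$. We use these standard facts.

* Orbits of pseudo-Anosov classes are quasi-geodesics in $\mathcal C(V)$ [MM1].
* *Bounded geodesic image* [MM2, Theorem 3.1]: there is $M$ such that the endpoints of a geodesic staying at distance at least $2$ from $\alpha$ have $d_\alpha$-distance at most $M$.
* If $T$ is a multitwist that twists nontrivially about $\alpha$, and $\bar x$ crosses $\alpha$, then $d_\alpha(\bar x,T^k\bar x)\to\infty$ as $|k|\to\infty$ [MM2].
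* The distance $d_\alpha(\bar x,\bar y)$ is bounded above in terms of $V$ and the intersection number of $\bar x$ and $\bar y$; see for example [CR].

**Proposition 6.1.** *Let $f,T\in\mathrm{Homeo}(\Sigma)$ preserve $P$. Suppose that $f$ represents a pseudo-Anosov class of $V$, that $T$ represents a nontrivial multitwist of $V$, and that $T$ fixes a vertex $o\in\mathcal C^\dagger(\Sigma)$ missing $P$. Then $\langle f,T\rangle$ contains two independent loxodromics of $\mathcal C^\dagger(\Sigma)$ that are inequivalent in $\mathrm{Homeo}(\Sigma)$.*

*Proof.* Let $\alpha$ be a curve about which $T$ twists nontrivially.

*Step 1: uniform quasi-geodesics.* Choose $j_0$ so that geodesics between points $f^j\bar o$ with $j\ge j_0$ stay at distance at least $2$ from $\alpha$, and likewise for $j\le-j_0$. By bounded geodesic image, $\{f^j\bar o:|j|\ge j_0\}$ has finite $d_\alpha$-diameter. Hence
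$$m_k:=\inf_{|i|,|j|\ge j_0}d_\alpha(f^i\bar o,T^kf^j\bar o)\longrightarrow\infty\qquad(|k|\to\infty).$$

Choose $k_0\geq1$ with $m_k>M$ for $|k|\ge k_0$. For such $k$ and for $|i|,|j|\ge j_0$, every geodesic from $f^i\bar o$ to $T^kf^j\bar o$ passes within $1$ of $\alpha$. Its length is therefore at least $d_V(f^i\bar o,\alpha)+d_V(\alpha,f^j\bar o)-2$. By (10) and $To=o$, there is $K$ such that
$$d^\dagger(f^io,T^kf^jo)\ge\frac{|i|+|j|}K-K\qquad(i,j\in\mathbb Z,\ |k|\ge k_0).$$

Thus $f$ is loxodromic, and $f_{(k)}=T^kfT^{-k}$ is independent of $f$ for $|k|\ge k_0$. Moreover,
$$\dots,\ f^{-2}o,\ f^{-1}o,\ o,\ T^kfo,\ T^kf^2o,\ \dots\tag{11}$$
is a quasi-geodesic from $f^-$ to $T^kf^+$, with constants independent of $k$.

*Step 2: for some $k\ge k_0$, the pair $(f^-,T^kf^+)$ is not in the closure of $\mathrm{Homeo}(\Sigma)\cdot(f^-,f^+)$.*

Suppose otherwise. By the Morse lemma there is $R$, independent of $k$, such that each finite part of (11) lies in the $R$-neighbourhood of some translate of $\langle f\rangle o$. Fix $J\ge j_0$ with $d_V(f^{\pm J}\bar o,\alpha)\ge2(R+3)+2$. For each $k\ge k_0$ there are then $h\in\mathrm{Homeo}(\Sigma)$ and $i\in\mathbb Z$ with
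$$d^\dagger(ho,f^{-J}o)\le R,\qquad d^\dagger(hf^io,T^kf^Jo)\le R.$$
Since $d^\dagger(o,f^io)\le2R+2d^\dagger(o,f^Jo)$, the integer $i$ lies in a finite set independent of $k$.

For each $i$ in this set, choose two smooth transverse curves adjacent to $o$ and $f^io$ respectively. Let $N$ bound the number of intersection points of these finitely many pairs.

Apply $h$ to the appropriate pair. Then move both curves off $P$ by a single homeomorphism close to the identity. This last move displaces each curve by at most $2$ in $\mathcal C^\dagger(\Sigma)$, since the curve stays disjoint from a parallel copy. We obtain curves $x,y$ missing $P$ with
$$|x\cap y|\le N,\qquad d^\dagger(x,f^{-J}o)\le R+3,\qquad d^\dagger(y,T^kf^Jo)\le R+3.$$
By (10) and the choice of $J$, geodesics from $\bar x$ to $f^{-J}\bar o$ and from $\bar y$ to $T^kf^J\bar o$ stay at distance at least $2$ from $\alpha$. So $d_\alpha(\bar x,\bar y)\ge m_k-2M$. For large $k$ this contradicts $|x\cap y|\le N$.

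*Step 3.* Take $k$ as in Step 2. By ping-pong, for large $j$ the element $g=f_{(k)}^jf^j$ is loxodromic and $(g^-,g^+)$ lies outside the same closure. By Lemma 2.2, $g\not\sim f$. The three conjugates $f,f_{(k)},f_{(2k)}$ are pairwise independent, so one of them is independent of $g$. That conjugate and $g$ are the required elements. ∎

## 7. Proofs of Theorem A and Corollary C

### 7.1 One action for each pair of pants

**Proposition 7.1.** *Let $S$ and $m$ be as in Theorem A, and let $G=\mathrm{Homeo}_0(S)$. There are a homomorphism $\iota\colon F^m\to\mathcal D(S)$ and bounded linear maps*
$$\Theta_1,\dots,\Theta_m\colon H^n_b(F)\to EH^n_b(G)\qquad(n\ge2)$$
*with $\iota^*\Theta_i=\mathrm{pr}_i^*$, where $\mathrm{pr}_i\colon F^m\to F$ is the $i$-th projection.*

*Proof.* Let $Y$ be one of the pairs of pants $Y_1,\dots,Y_m$, or let $Y=S$ if $S$ is the torus. Choose a set $P_0$ of two interior points of $Y$.

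Choose two smooth discs in $\operatorname{int}Y$, each containing $P_0$ in its interior, whose boundaries fill $\operatorname{int}Y\setminus P_0$. For instance, take one such disc and its image under a high power of a pure pseudo-Anosov class. Let $T_1,T_2$ be area-preserving right-handed twists supported in thin annuli around the two boundaries. Each is supported in a slightly larger disc in $\operatorname{int}Y$, so $T_1,T_2\in\mathcal D(S)$. By Thurston's construction [FM], $T_1T_2^{-1}$ represents a pseudo-Anosov class of $\operatorname{int}Y\setminus P_0$.

If $S$ is the torus, apply Proposition 6.1 to $f=T_1T_2^{-1}$ and $T=T_1$, with $o$ disjoint from the disc supporting $T_1$. Then apply Theorem B.

Otherwise $\pi_1(S)$ has trivial centre. So each element of $G$ has a unique lift to the universal cover that commutes with all deck transformations, obtained by lifting an isotopy from the identity. These lifts define an action of $G$ on every cover of $S$. An element supported in a disc acts with support in the preimage of that disc.

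Let $Y'\to Y$ be the cover given by the homomorphism $\pi_1(Y)\to\mathbb Z/5$ that sends the three boundary loops to $1,1,3$. It has Euler characteristic $-5$ and three boundary components, hence genus $2$.

Let $S'\to S$ be the cover corresponding to $\pi_1(Y')\le\pi_1(S)$. The surface $S'$ consists of $Y'$ with a half-open annulus attached to each boundary component. Its end compactification $\Sigma$ is a closed orientable surface of genus $2$. The group $G$ acts on $\Sigma$ by homeomorphisms, and so acts on $\mathcal C^\dagger(\Sigma)$.

Let $P\subset\Sigma$ consist of the three ends and the ten preimages of $P_0$ in $Y'$. The maps $T_1,T_2$ preserve $Y'$ and $P$, and are the identity near $\partial Y'$. On each of the three once-marked discs outside $Y'$ they are isotopic to the identity, relative to the boundary and the marked point, by the Alexander trick. Their mapping classes on
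$$V=\Sigma\setminus P\cong\operatorname{int}Y'\setminus P$$
are therefore lifts of their mapping classes on $\operatorname{int}Y\setminus P_0$. In particular, $T_1T_2^{-1}$ is pseudo-Anosov on $V$, and $T_1$ is a nontrivial multitwist.

Choose a nonseparating curve $o\subset\operatorname{int}Y'$ disjoint from the five lifts of the disc supporting $T_1$. By Proposition 6.1, $\langle T_1,T_2\rangle$ contains independent loxodromics that are inequivalent in $\mathrm{Homeo}(\Sigma)$, and hence in $G$.

Do this for each $Y_i$, obtaining a surface $\Sigma_i$ and a base point $o_i$. Theorem B gives maps $\Theta_i$ and embeddings $\iota_i\colon F\to\mathcal D(S)$ supported in $Y_i$. The images commute, so they define a homomorphism $\iota\colon F^m\to\mathcal D(S)$.

For $j\ne i$, every element of $\iota_j(F)$ is a product of maps supported in discs disjoint from $Y_i$. It therefore acts trivially on $Y_i'$ and fixes $o_i$. Hence
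$$\iota(u_1,\dots,u_m)\,o_i=\iota_i(u_i)\,o_i.$$
The classes in the image of $\Theta_i$ are pulled back under the orbit map of $o_i$. Thus $\iota^*\Theta_i=\mathrm{pr}_i^*\iota_i^*\Theta_i=\mathrm{pr}_i^*$. ∎

### 7.2 Products

Cross products on powers of $F$ were used to raise the degree in [Lö, Ni, Bra]. We need a form of the slant product argument that allows several factors of degree three.

**Lemma 7.2.** *Let $K$ be a group, and let $\zeta\in H^q_b(F)$ have positive seminorm. Then the map $H^p_b(K)\to H^{p+q}_b(K\times F)$, $\omega\mapsto\omega\times\zeta$, has a bounded linear left inverse.*

*Proof.* We use homogeneous cochains, not necessarily alternating. Choose a cocycle representing $\zeta$, again written $\zeta$. By Hahn–Banach there is a bounded functional $\Lambda$ on the bounded invariant $q$-cochains of $F$ that vanishes on coboundaries of bounded cochains and has $\Lambda(\zeta)=1$.

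For a bounded cochain $\eta$ on $K\times F$ and a simplex $\sigma$ of $K$, put
$$(\eta/\Lambda)(\sigma)=\Lambda\big(\sigma'\mapsto\eta(\sigma\times\sigma')\big),$$
where $\sigma\times\sigma'$ is the shuffle product. This operator is bounded in each degree. For a $p$-simplex $\sigma$,
$$\partial(\sigma\times\sigma')=\partial\sigma\times\sigma'+(-1)^p\sigma\times\partial\sigma'.$$
Since $\Lambda$ kills coboundaries, $(\delta\eta)/\Lambda=\delta(\eta/\Lambda)$.

If $\omega$ is an alternating cocycle, only the trivial shuffle contributes to $(\omega\times\zeta)(\sigma\times\sigma')$, and the value is $\omega(\sigma)\zeta(\sigma')$. So $(\omega\times\zeta)/\Lambda=\omega$. ∎

### 7.3 Conclusion

We use two known facts about $F$. The quotients of $H^2_b(F)$ and $H^3_b(F)$ by their zero-seminorm subspaces have dimension $2^{\aleph_0}$; this goes back to Brooks in degree two (see [Fr]) and is due to Soma [So1] in degree three. The zero-seminorm subspace of $H^3_b(F)$ also has dimension $2^{\aleph_0}$ [So2, FFPS].

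*Proof of Theorem A.* Let $p\ge2$, and let $q=0$ or $2\le q\le3m-3$. Write $q=q_2+\dots+q_k$ with $1\le k\le m$ and each $q_i\in\{2,3\}$. Choose $\zeta_i\in H^{q_i}_b(F)$ of positive seminorm. Define
$$\Psi\colon H^p_b(F)\to EH^{p+q}_b(\Gamma),\qquad\Psi(\omega)=\big(\Theta_1\omega\smile\Theta_2\zeta_2\smile\dots\smile\Theta_k\zeta_k\big)\big|_\Gamma.$$
This is a bounded linear map. By Proposition 7.1, the pullback of $\Psi(\omega)$ to $F^k\le F^m$ is $\omega\times\zeta_2\times\dots\times\zeta_k$.

By Lemma 7.2, applied $k-1$ times, $\Psi$ has a bounded left inverse. So $\Psi$ is injective, and $\Psi(\omega)$ has zero seminorm exactly when $\omega$ does. Taking $p\in\{2,3\}$ gives (1). Taking $p=3$ gives (2). Taking $q=0$ gives (3). ∎

*Proof of Corollary C.* By Lemma 2.3, Theorem B applies. The map $\Theta$ is bounded and has the bounded left inverse $\iota^*$, so we conclude as above. ∎

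## References

[BF] M. Bestvina, K. Fujiwara, *Bounded cohomology of subgroups of mapping class groups*, Geom. Topol. 6 (2002), 69–89.

[Bö] L. Böke, *Non-orientable surfaces have stably unbounded homeomorphism group*, arXiv:2602.10707.

[BHW] J. Bowden, S. Hensel, R. Webb, *Quasi-morphisms on surface diffeomorphism groups*, J. Amer. Math. Soc. 35 (2022), 211–231.

[Bra] M. Brandenbursky, *Bounded cohomology of transformation groups in all degrees*, arXiv:2610.11327.

[BrM] M. Brandenbursky, M. Marcinkowski, *Bounded cohomology of transformation groups*, Math. Ann. 382 (2022).

[BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[BuM] M. Bucher, N. Monod, *The bounded cohomology of $\mathrm{SL}_2$ over local fields and S-arithmetic groups*, Int. Math. Res. Not. (2019); arXiv:1609.05013.

[CR] Y.-E. Choi, K. Rafi, *Comparison between Teichmüller and Lipschitz metrics*, J. London Math. Soc. 76 (2007).

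[FM] B. Farb, D. Margalit, *A primer on mapping class groups*, Princeton University Press, 2012.

[FFPS] F. Franceschini, R. Frigerio, M. B. Pozzetti, A. Sisto, *The zero norm subspace of bounded cohomology of acylindrically hyperbolic groups*, Comment. Math. Helv. 94 (2019).

[Fr] R. Frigerio, *Bounded cohomology of discrete groups*, Math. Surveys Monogr. 227, AMS, 2017.

[FPS] R. Frigerio, M. B. Pozzetti, A. Sisto, *Extending higher-dimensional quasi-cocycles*, J. Topol. 8 (2015).

[GH] É. Ghys, P. de la Harpe (eds.), *Sur les groupes hyperboliques d'après Mikhael Gromov*, Birkhäuser, 1990.

[HM] M. Handel, L. Mosher, *Second bounded cohomology and WWPD*, Kyoto J. Math. 61 (2021).

[HQR] C. Horbez, Y. Qing, K. Rafi, *Big mapping class groups with hyperbolic actions: classification and applications*, J. Inst. Math. Jussieu 21 (2022).

[JL] Y. Jia, Y. Long, *Fine projection complex and subsurface homeomorphisms with positive stable commutator length*, arXiv:2604.12974.

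[Ki] M. Kimura, *Bounded cohomology of volume-preserving diffeomorphism groups*, PhD thesis, University of Tokyo.

[Lö] C. Löh, *A note on bounded-cohomological dimension of discrete groups*, J. Math. Soc. Japan 69 (2017).

[MM1] H. Masur, Y. Minsky, *Geometry of the complex of curves I: Hyperbolicity*, Invent. Math. 138 (1999).

[MM2] H. Masur, Y. Minsky, *Geometry of the complex of curves II: Hierarchical structure*, Geom. Funct. Anal. 10 (2000).

[MN] N. Monod, S. Nariman, *Bounded and unbounded cohomology of homeomorphism and diffeomorphism groups*, Invent. Math. 232 (2023), 1439–1475.

[Ni] M. Nitsche, *Higher-degree bounded cohomology of transformation groups*, preprint, 2021.

[Ra] A. J. Rasmussen, *WWPD elements of big mapping class groups*, arXiv:1909.06680.

[So1] T. Soma, *Bounded cohomology and topologically tame Kleinian groups*, Duke Math. J. 88 (1997).

[So2] T. Soma, *The zero-norm subspace of bounded cohomology*, Comment. Math. Helv. 72 (1997).
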